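# Hamilton cycles in directed and undirected expanders of constant degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every regular graph of large degree $d$ with edge expansion at least $d^{1-c}$ is Hamiltonian, where $c>0$ is an absolute constant. No relation between $d$ and the number of vertices is assumed. This proves the folklore conjecture that a constant relative spectral gap forces Hamiltonicity in regular graphs of large degree. We also prove a directed theorem that needs no regularity. It implies the directed analogue of the Krivelevich–Sudakov conjecture and an asymptotically sharp Ghouila-Houri theorem relative to every regular digraph. The main new tool is a Hamilton router with linearly many terminals.

## 1. Introduction

Digraphs have no loops or parallel arcs, but may have opposite arcs. A graph is regarded as a symmetric digraph. We write $e(S,T)$ for the number of arcs from $S$ to $T$, where the sets may overlap. An *$(n,d,\lambda)$-digraph* has $n$ vertices, all in- and out-degrees equal to $d$, and second singular value at most $\lambda$, where $\lambda\le d$. The symmetric ones are the usual $(n,d,\lambda)$-graphs.

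### Previous results

Hefetz, Steger and Sudakov [8] proved that, for $p\gg \log n/\sqrt n$, asymptotically almost surely every spanning subdigraph of $\mathcal D(n,p)$ with in- and out-degrees at least $(1/2+\varepsilon)np$ is Hamiltonian. Ferber, Nenadov, Noever, Peter and Škorić [7] reached $p\gg\log^8 n/n$, and Montgomery [14] reached the optimal range. Robust outexpanders are Hamiltonian by Kühn, Osthus and Treglown [12] when they are dense, and by Lo and Patel [13] in a somewhat sparser range. To our knowledge, no spectral or expansion condition was known to force Hamiltonicity in general digraphs of bounded degree.

More is known for graphs.

- Draganić, Montgomery, Munhá Correia, Pokrovskiy and Sudakov [5] proved the conjecture of Krivelevich and Sudakov [11] that $(n,d,\lambda)$-graphs with $d/\lambda\ge C$ are Hamiltonian.
- Draganić, Kim, Lee, Munhá Correia, Pavez-Signé and Sudakov [3] extended this to spanning subgraphs of minimum degree $(1/2+\varepsilon)d$. Their $C$ is of tower type in $1/\varepsilon$, and they ask for the optimal dependence.
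- A folklore conjecture [16, Conjecture 1.1] states that $\lambda\le(1-\delta)d$ suffices for Hamiltonicity when $d\ge d_0(\delta)$. Bradač and Janzer [2] proved this for $d\ge(\delta^{-1}\log n)^{10^9}$, and Müyesser [16] for $d\ge C\delta^{-6}\log^3n$.
- Bradač and Janzer also treat regular edge-expanders of at least polylogarithmic degree that are bipartite or far from bipartite. For arbitrary regular edge-expanders they need $d\ge n^{1-\eta}$.

### New results

Throughout, $c=1/500$ and $d_0$ is a sufficiently large absolute constant.

**Theorem A.** Let $d\ge d_0$, and let $G$ be a digraph on $n\ge2$ vertices with all in- and out-degrees at most $d$. Suppose that
$$e(S,T)\ge d^{1-c}\min(|S|,|T|)\qquad\text{whenever }|S|+|T|=n. \tag{1}$$
Then $G$ has a directed Hamilton cycle.

**Theorem B.** Let $d\ge d_0$, and let $G$ be a $d$-regular graph on $n$ vertices in which at least $d^{1-c}|S|$ edges leave every set $S$ with $|S|\le n/2$. Then $G$ is Hamiltonian. In particular, this holds if the second largest eigenvalue is at most $d-2d^{1-c}$.

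Theorem B proves the folklore conjecture with $d_0(\delta)$ polynomial in $1/\delta$. It needs no assumption on the least eigenvalue or on the distance from bipartiteness.

**Corollary C.** Let $d\ge d_0$. Every spanning subdigraph of an $(n,d,\lambda)$-digraph with all in- and out-degrees at least
$$\frac{d+\lambda}{2}+d^{1-c}$$
is Hamiltonian. In particular, an $(n,d,\lambda)$-digraph with $\lambda\le d-2d^{1-c}$ is Hamiltonian.

We always have $\lambda^2\ge d(n-d)/(n-1)\ge1$, so $d/\lambda\ge C$ forces $d\ge C$. Hence Corollary C contains the directed analogue of the Krivelevich–Sudakov conjecture. It also replaces the tower-type bound of [3] by a polynomial one, and by the optimal linear one when $d$ is large in terms of $\varepsilon$. The term $(d+\lambda)/2$ is sharp (Section 6).

**Corollary D.** For every $\varepsilon>0$ there is $C$ such that the following holds. If a spanning subgraph of an $(n,d,\lambda)$-graph with $d/\lambda\ge C$ is oriented so that all in- and out-degrees are at least $(3/8+\varepsilon)d$, then it has a directed Hamilton cycle.

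For complete host graphs this is the theorem of Kelly, Kühn and Osthus [10], where $3/8$ is best possible.

### Method

A *Hamilton router* closes any system of paths between its terminals into a single cycle. The notion is due to Bowtell, Montgomery, Müyesser and Pokrovskiy (see [16]) and descends from the sorting networks used in [5, 9]. Those constructions spend at least logarithmically many vertices per terminal. For constant degree we want a router with linearly many terminals.

We obtain one by giving up control of the permutation that a gadget induces. Our gadget, a *sorter*, only keeps a chosen set of inputs away from a fixed set of outputs. This is enough to increase the order of a router by a constant factor. A large sorter needs no connections between prescribed pairs of terminals, so it is cheap to embed, and the costs sum geometrically.

The recursion is in the spirit of Pippenger's superconcentrators [17]. We also use robustly matchable graphs as in Montgomery [15], the online matching argument of Feldman, Friedman and Pippenger [6] with rollback as in [4], and the local lemma over connected sets as in Bilu and Linial [1].

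### Conventions

Put $x=d^{1/500}$. Asymptotic notation refers to $d\to\infty$, uniformly in $n$, and implicit constants are absolute. The host digraph $G$ has vertex set $V$, with $|V|=n$, and in- and out-degrees at most $d$.

Let $N_G(v)$ be the set of all in- and out-neighbours of $v$. A non-negative function $f$ is *$\eta$-sparse* if $\sum_{u\in N_G(v)}f(u)\le\eta d$ for every $v\in V$. A set is $\eta$-sparse if its indicator function is. Functions and matrices are extended to sets by summation.

An *$I$–$O$ path system* is a family of vertex-disjoint directed paths whose sets of first and last vertices are exactly $I$ and $O$.

## 2. Four combinatorial lemmas

A *router of order $m$* is a digraph with disjoint $m$-sets $I$ of inputs and $O$ of outputs with the following property. For every bijection $\psi:O\to I$, there is a spanning $I$–$O$ path system that forms a single cycle together with the arcs $o\to\psi(o)$.

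A *sorter* is a digraph with disjoint vertex sets $Z,E,T_1,T_2$ with the following property. For every $Z'\subseteq Z$ with $|Z'|\le|T_1|$, there is a spanning $(Z\cup E)$–$(T_1\cup T_2)$ path system with no path from $Z'$ to $T_1$. The *gain* of the sorter is $|T_1|-|E|=|Z|-|T_2|$.

**Lemma 1.** Take a router of order $m$ and a disjoint sorter of gain $g$ with $|E|,|T_2|\le m$. Add disjoint directed paths, with new internal vertices, from all of $T_2$ to distinct vertices of $I$, and from distinct vertices of $O$ to all of $E$. Let $I'\subseteq I$ and $O'\subseteq O$ be the terminals not used by these paths. The result is a router of order $m+g$ with inputs $Z\cup I'$ and outputs $T_1\cup O'$.

*Proof.* Let $\psi:T_1\cup O'\to Z\cup I'$ be a bijection. Take the sorter's path system for $Z'=\psi(T_1)\cap Z$, together with the added paths and the arcs of $\psi$. In this union every in- and out-degree is one, except that vertices of $O$ have in-degree zero and vertices of $I$ have out-degree zero.

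A cycle in the union avoids $I\cup O$. It therefore consists of sorter paths and arcs of $\psi$ from $T_1$ to $Z$, so it contains a sorter path from $Z'$ to $T_1$. This is impossible. The union is thus an $O$–$I$ path system, and the original router completes it to a single spanning cycle. ∎

An *alternating path* has the form
$$u_0\to v_1\leftarrow u_1\to v_2\leftarrow\cdots\leftarrow u_\ell\to v_{\ell+1}.$$
Its *source* is $u_0$, its *sink* is $v_{\ell+1}$, and its *backward arcs* are $u_i\to v_i$ for $1\le i\le\ell$. A *route system* is a non-empty family of alternating paths, called *routes*, of a common length at least three, such that:

- a vertex has the same position on every route containing it;
- any two backward arcs are equal or vertex-disjoint;
- routes with different sources and different sinks are vertex-disjoint.

A *spine* for the system is a directed path that avoids the sources and sinks and contains all backward arcs, in non-decreasing order of position.

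**Lemma 2.** Let $\Lambda$ be a spine from $a$ to $b$. Suppose some routes match a set $S$ of sources bijectively to a set $T$ of sinks. Then there is an $(S\cup\{a\})$–$(T\cup\{b\})$ path system with vertex set $S\cup T\cup V(\Lambda)$, using only arcs of the spine and the routes.

*Proof.* The chosen routes are disjoint. Delete their backward arcs from $\Lambda$ and add their other arcs. Vertices of $\Lambda$ keep their in- and out-degrees. Each vertex of $S$ gains one outgoing arc, and each vertex of $T$ gains one incoming arc. Every arc goes forward in the order "$S$, then $\Lambda$, then $T$", so there is no cycle. ∎

**Lemma 3.** Let a bipartite graph have parts $I,O$ and an edge between any $g$ vertices of $I$ and any $g$ vertices of $O$. Fix *cores* $I_0\subseteq I$ and $O_0\subseteq O$ of size $5g$. One can delete fewer than $g$ vertices from each part so that the following holds. If $I'\subseteq I$ and $O'\subseteq O$ are equal-sized sets of surviving vertices that contain all surviving core vertices, then there is a perfect matching between $I'$ and $O'$.

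*Proof.* Choose an inclusion-maximal pair $I_b\subseteq I$, $O_b\subseteq O$, each of size at most $2g$, such that
$$|N(I_b)\cap (O_0\setminus O_b)|\le|I_b|,\qquad |N(O_b)\cap (I_0\setminus I_b)|\le|O_b|.$$
If $|I_b|\ge g$, the first left-hand side exceeds $5g-g-2g=2g$, a contradiction. So $|I_b|<g$, and likewise $|O_b|<g$. Delete these two sets. By maximality, every set $S$ of at most $g$ survivors in one part has at least $|S|$ surviving neighbours in the opposite core.

If there is no perfect matching, Hall's theorem gives $S\subseteq I'$ and $T\subseteq O'$ with no edge between them and $|S|+|T|>|I'|$. One of them, say $S$, has size less than $g$. Then $|T|\le|O'|-|S|$, a contradiction. ∎

The next lemma is essentially from [6].

**Lemma 4.** Let $s$ be a positive integer. Suppose that in a bipartite graph every set $S$ of at most $2s$ left vertices has at least $2|S|$ neighbours. Then there is a family of *good* matchings that contains the empty matching, is closed under deleting edges, and has the following property. A good matching with fewer than $s$ edges can be extended by an edge at any prescribed unmatched left vertex, and remain good.

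*Proof.* Call $M$ good if
$$f(S):=|N(S)\setminus V(M)|-|S\setminus V(M)|\ge0$$
for all left sets $S$ with $|S|\le2s$. The empty matching is good, and deleting an edge of $M$ does not decrease $f$.

Let $M$ be good with $|M|<s$, and let $v$ be an unmatched left vertex. Call $S$ *tight* if $|S|\le2s$ and $f(S)=0$. Since $f(S)\ge|S|-|M|$, tight sets have size less than $s$. As $f$ is submodular, the union of two tight sets is tight. So the union $T$ of all tight sets avoiding $v$ is tight.

Since $f(T\cup\{v\})\ge0$, the vertex $v$ has a neighbour $y\notin N(T)\cup V(M)$. Adding $vy$ decreases $f(S)$ only if $v\notin S$ and $y\in N(S)$, and then only by one. Such a set $S$ is not tight. ∎

## 3. Subdivided strong expanders

A *mixing weighting* of $G$ is a non-negative $V\times V$ matrix $P$, supported on arcs of $G$ and with entries at most $2x/d$, together with *sides* $X,Y$. It must be of one of two kinds:

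- **(I)** $X=Y=V$ and $P$ is doubly stochastic.
- **(II)** $X,Y$ partition $V$, and $P$ is symmetric, vanishes on $X\times X$ and $Y\times Y$, and has row sums in $[1/2,1]$.

We also require that the bipartite graph on disjoint copies of $X$ and $Y$, with edge weights $P(u,v)$, has conductance at least $x^{-2}/4$. That is, a set with at most half of the total weighted degree sends at least this fraction of its weighted degree to its complement. Kind (II) is needed only for Theorem B.

In both kinds we call $X$ and $Y$ *opposite*, and write $\pi(v)=P(v,V)=P(V,v)$. Note that $\pi(X)=\pi(Y)\in[n/4,n]$, that $|X|,|Y|\ge n/3$, and that $n\ge d/(4x)\ge x^{498}$.

A *forward step* from $u$ moves to $v$ with probability $P(u,v)/\pi(u)$. A *backward step* uses $P(v,u)/\pi(u)$. Both preserve the measure $\pi$. Let $t$ be the least odd integer with $t\ge x^5$, and put $\zeta=e^{-x/32}$.

Cheeger's inequality [18] says that a reversible chain of conductance $\Phi$ has second eigenvalue at most $1-\Phi^2/2$. Hence the $X\times Y$ matrix $P(u,v)/\sqrt{\pi(u)\pi(v)}$ has second singular value at most $1-x^{-4}/32$.

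Let $K$ be the transition matrix of any fixed sequence of at least $t$ forward or backward steps. If $S$ lies in one side and $T$ in the side reached from it, then
$$\Big|\sum_{v\in S}\pi(v)K(v,T)-\frac{\pi(S)\pi(T)}{\pi(X)}\Big|\le\zeta\sqrt{\pi(S)\pi(T)}.$$
Therefore
$$\frac{|S||T|}{4n}-\zeta\sqrt{|S||T|}\ \le\ K(S,T)\ \le\ \frac{8|S||T|}{n}+2\zeta\sqrt{|S||T|}. \tag{2}$$

For the rest of this section, fix a mixing weighting, a number $h\in[x^{-36},x^{-22}]$ and an $x^{-7}$-sparse set $F$. A subset $A$ of a side is *$h$-uniform* if $|A|=\lfloor4hn\rfloor$, it is $200h$-sparse, and $P(v,A),P(A,v)\in[h/4,100h]$ for every $v$ in the opposite side.

**Lemma 5.** Each side contains an $h$-uniform set disjoint from $F$.

*Proof.* Give the vertices of the side outside $F$ independent uniform labels in $[0,1]$. Let $A_p$ be the set of those with label at most $p$. For $p\in\{h,48h\}$, require that $A_p$ is $4p$-sparse and that $P(v,A_p),P(A_p,v)\in[p/4,2p]$ for $v$ in the opposite side.

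The expectations of these weights lie in $[(1/2-o(1))p,\,p]$. By Hoeffding's inequality, the requirements at a given vertex fail with probability $\exp(-\Omega(h^2d/x))$. The dependency degree is $O(d^2)$, so the local lemma satisfies all of them. Summing the weights over $v$ gives $|A_h|\le4hn\le|A_{48h}|$. Any set of size $\lfloor4hn\rfloor$ between $A_h$ and $A_{48h}$ works. ∎

**Lemma 6.** There is an absolute constant $c_0>0$ such that the following holds with $s=\lfloor c_0hn\rfloor$. Let $A\subseteq A^*$ and $B\subseteq B^*$, where $A$ and $B$ are $h$-uniform. Suppose that $U=A^*\cup B^*$ satisfies $P(v,U),P(U,v)\le400h$ for all $v$. Choose a type, *directed* or *alternating*. For the alternating type, assume that $A^*$ and $B^*$ lie in opposite sides.

Then there is a digraph $\Gamma$ on $U$ with $O(hn)$ arcs, all from $A^*$ to $B^*$, with these properties.

1. Each arc $uv$ is represented by a path of the chosen type from $u$ to $v$ in the support of $P$. Its length is $t$ or $t+1$, and is exactly $t$ in the alternating type.
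2. These paths are internally disjoint. Their internal vertices avoid $U\cup F$ and form an $x^{11}h$-sparse set.
3. Each $S\subseteq A^*$ with $|S|\le2s$ has at least $8|S|$ out-neighbours in $B$. Each $S\subseteq B^*$ with $|S|\le 2s$ has at least $8|S|$ in-neighbours in $A$.
4. There is an arc from $S$ to $T$ whenever $S\subseteq A$ and $T\subseteq B$ both have size at least $10^{-5}s$.

We call $\Gamma$, together with its representing paths, a *network*.

*Proof.* We use the following form of the local lemma. Suppose each bad event $\mathcal E$ is determined by a set of $|\mathcal E|$ independent variables, and let $0<\theta\le1$. If for every variable $\omega$
$$\sum_{\mathcal E\text{ involving }\omega}\Pr(\mathcal E)\,e^{\theta|\mathcal E|}\le\theta/2, \tag{3}$$
then all bad events can be avoided. Indeed, the weights $y_{\mathcal E}=\Pr(\mathcal E)e^{\theta|\mathcal E|}\le1/2$ satisfy $\prod_{\mathcal E'\sim\mathcal E}(1-y_{\mathcal E'})\ge e^{-\theta|\mathcal E|}$, which is the usual asymmetric condition.

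We choose absolute constants in the order $c_0$, $\theta$, $a$, where $a\ge2$ is an integer, and put $D=9a$. The letter $C$ denotes absolute constants independent of these choices.

**The random walks.** From every $v\in A^*$ start $D$ walks. In the directed type all steps are forward. In the alternating type the steps alternate, starting with a forward step. The length is $t$ if this leads to the side of $B$, and $t+1$ otherwise. The last step is conditioned, given the current vertex, to land in $B$. This multiplies its probabilities on $B$ by a factor between $1/(200h)$ and $4/h$.

Similarly, from every $v\in B^*$ start $D$ walks ending in $A$, with forward and backward steps interchanged. All these walks are independent, and they are our variables. As $|U|\le800hn$, there are at most $CDhn$ of them.

After one step, the expected number of walks at any given vertex is at most $CDh$. Since $\pi$ is stationary and lies in $[1/2,1]$, such a bound holds after every unconditioned step. Together with (2), this gives three estimates.

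- (a) For every $z$ and $i$, the expected number of walks with $z$ as their $i$th internal vertex is at most $CDh$. The expected number starting or ending at $z$ is at most $CD$.
- (b) For every $r$-set in $U$, the expected number of walks with both ends in it is at most $CDr\,(r/(hn)+\zeta/h)$.
- (c) For $S,T$ as in property 4, the expected number of walks from $S$ of the first family that end in $T$ is at least $c_1Dhn$, where $c_1>0$ depends only on $c_0$.

Here and below we use $\zeta/h=o(1)$. We now list the bad events and bound their contributions to (3).

**Collisions.** It is bad if a walk repeats a vertex or has an internal vertex in $U\cup F$. This has probability $O(t^2x/(dh)+th+tx^{-6})=o(1)$. It is also bad if two given walks share an internal vertex. By (a), these events contribute $O(t^2Dh)=o(1)$.

**Overloaded neighbourhoods.** Put $k=\lfloor x^{11}hd/t\rfloor$. For every vertex $v$ and every set of $k$ walks, it is bad if all of them have an internal vertex in $N_G(v)$. By (a), the expected number of walks with an internal vertex in $N_G(v)$ is at most $\mu=CDthd=o(k)$. The interior of one walk meets at most $2dt$ neighbourhoods. So the contribution is at most
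$$2dt\,e^k\frac{\mu^{k-1}}{(k-1)!}=o(1).$$

**Dense sets.** Let $2\le r\le18s$. Specify a tree on $r$ vertices of $U$, distinct walks assigned to its edges, and $(a-1)r$ further walks, all starting in its vertex set. It is bad if each assigned walk has the ends of its edge, and each further walk ends in the vertex set of the tree.

Weight each pair of vertices by the expected number of walks with those ends. By (a), weighted degrees are at most $CD$. There are at most $4^r$ rooted plane trees on $r$ vertices. Hence the probabilities for the assigned walks, summed over all trees containing the start of $\omega$ and all assignments, total at most $(4CD)^r$.

By (b), the sum of the probabilities over the choices of further walks is at most
$$\left(\frac{eCD(18c_0+o(1))}{a-1}\right)^{(a-1)r}\le e^{-2(a-1)r}$$
if $c_0$ is small. This choice of $c_0$ is independent of $a$, since $D/(a-1)\le18$. Each event involves at most $ar$ walks. So the contribution is at most $\sum_{r\ge2}(4CDe^{2-a})^r$, which tends to zero as $a\to\infty$.

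**Failure of property 4.** Treat this as one event involving all walks. By (c), its probability is at most $2^{8hn}e^{-c_1Dhn}$. Choose $\theta$ so that $\theta$ times the number of walks is at most $c_1Dhn/2$. For large $a$ the contribution is then $o(1)$.

Thus (3) holds when $a$, and then $d$, are large. Take an outcome with no bad event. Make each walk an arc from $A^*$ to $B^*$, reading the walks of the second family in reverse, and discard parallel arcs. Properties 1, 2 and 4 hold.

Suppose property 3 fails for $S$. Then the $D|S|$ relevant walks from $S$ form a loopless multigraph on fewer than $9|S|\le18s$ vertices. Some component has $r\ge2$ vertices and at least $ar$ edges. This gives a dense-set event, a contradiction. ∎

## 4. The absorber

**Proposition 7.** Let $(P,X,Y)$ be a mixing weighting of $G$, and let $F$ be $x^{-8}$-sparse. There is an $x^{-10}$-sparse set $R\subseteq V\setminus F$ with $|R\cap X|=|R\cap Y|$ and the following property.

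Let $w$ be a non-negative weighting of the arcs of an acyclic subdigraph of $G-R$. For $v\notin R$ define the *deficits* $f^+(v)=1-w(v,V)$ and $f^-(v)=1-w(V,v)$, and set them to zero on $R$. Suppose that $f^+$ and $f^-$ are non-negative and $x^{-38}$-sparse, and that
$$f^+(X)=f^-(Y). \tag{4}$$
Then $G$ has a directed Hamilton cycle.

Condition (4) is automatic for kind (I).

*Proof.* **Step 1: four networks.** By Lemma 5, choose the following sets, disjoint from each other and from $F$:

- $x^{-36}$-uniform sets $A_1,B_2\subseteq X$ and $B_1,A_2\subseteq Y$;
- $x^{-35}$-uniform sets $A_3,A_3'\subseteq X$ and $B_3,B_3'\subseteq Y$;
- an $x^{-22}$-uniform set $H\subseteq X$.

Apply Lemma 6 four times. Each time, the forbidden set consists of $F$ and all vertices chosen so far, and it remains $x^{-7}$-sparse.

For $i=1,2$, take an alternating network $\Gamma_i$ with $A^*=A=A_i$ and $B^*=B=B_i$. Take an alternating network $\Gamma_3$ with $A=A_3$, $B=B_3$, $A^*=A_3\cup A_3'$ and $B^*=B_3\cup B_3'$.

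Let $W$ be the set of all vertices of these three networks, including those on representing paths. It is $O(x^{-24})$-sparse, so $P(v,W),P(W,v)=O(x^{-23})$. We may therefore take a directed network $\Gamma_4$ with $A=B=H$ and $A^*=B^*=H\cup W$.

The union of the four networks is $x^{-10}$-sparse and avoids $F$. We build $R$ inside it. Write $s_i$ for the parameter $s$ of $\Gamma_i$, and put
$$m_*=|A_1|+|A_2|+2=\Theta(x^{-36}n).$$

**Step 2: growing trees.** In $\Gamma_i$, for $i=3,4$, give each vertex of $A^*$ two *out-slots*, adjacent to its out-neighbours in $B$. Give each vertex of $B^*$ two *in-slots*, adjacent to its in-neighbours in $A$. Any $r\le2s_i$ slots include slots of one kind at $r/4$ or more vertices, so they have at least $2r$ neighbours.

We maintain a good matching of slots, as in Lemma 4, and call a vertex *occupied* if it is matched to a slot. While fewer than $s_i$ vertices are occupied, we can use any free slot to attach an unoccupied vertex as a child. We can also release occupied vertices.

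Each operation below temporarily occupies at most $s_i/10$ vertices. Its *cost* is the number that remain occupied afterwards. Step 5 shows that the total cost is $o(s_i)$, so all operations can be carried out.

**Step 3: links.** Let $S,T\subseteq W$ be disjoint $r$-sets with $1\le r\le s_4/100$. Assume that in $\Gamma_4$ the vertices of $S$ have free out-slots and those of $T$ have free in-slots. Choose $j\ge0$ with $s_4/200<r2^j\le s_4/100$.

Give each vertex of $S$ one child, and grow a complete binary out-tree of depth $j$ from that child. Grow in-trees at $T$ in the same way. By property 4, some arc goes from an out-leaf to an in-leaf. Keep the resulting path from $S$ to $T$ and release the other new vertices. The corresponding directed path of $G$ is called a *link*, and it costs $O(\log(n/r))$. The interiors of all links are disjoint and avoid $W$.

Since $\sum_{i\le r}\log(n/i)=O(r\log(n/r))$, repetition gives three operations.

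- **Linking two sets.** Two $r$-sets can be linked according to some bijection at cost $O(r\log(n/r))$.
- **Concatenating.** At the same cost, $r$ disjoint arcs inside $W$ can be joined into one directed path, in some order. While $i\ge2$ paths remain, link the last vertex of one of $\lfloor i/2\rfloor$ paths to the first vertex of one of $\lfloor i/2\rfloor$ others.
- **Building a spine.** A route system inside $W$ with $r$ routes of length $\ell$ can be given a spine at cost $O(\ell r\log(n/r))$. Concatenate the backward arcs at each position, and then link the resulting paths in order of position.

Below, each vertex of $W$ starts at most one link and ends at most one link, so the necessary slots are free.

**Step 4: sorters.** Regard $\Gamma_3$ as an undirected bipartite graph. A path in it from $A_3'$ to $B_3'$ corresponds to an alternating path of $G$. Each sorter will use fresh sources from $A_3'$ and fresh sinks from $B_3'$.

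A *source tree* is rooted in $A_3'$, and its root has one child. Every vertex in $B_3$ has one child, and every non-leaf in $A_3$ has two. There are $2^j$ leaves, all in $A_3$ and at depth $2j+2$. *Sink trees* are defined symmetrically.

Given $r\le s_3/100$ sources and $r$ sinks, grow disjoint trees at all of them, where $s_3/200<r2^j\le s_3/100$. Each arc from a source leaf to a sink leaf determines an alternating path of $G$ of length $(4j+5)t$.

These paths form a route system. Positions are consistent because all trees have the same depth. Routes with different sources and different sinks use different trees and different connecting arcs. Finally, at each non-root tree vertex exactly one edge of $\Gamma_3$ is ever traversed from $B_3$ to $A_3$, so distinct backward arcs are disjoint.

*Small sorters.* Take two sources and two sinks. Apply the construction four times with $r=1$, once for each source–sink pair, using property 4 and keeping one route each time. The four routes have equal length and are internally disjoint. So their union is a cycle with arcs
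$$u_i\to v_i,\qquad u_i\to v_{i+1}\qquad(i\in\mathbb Z_{2k}),$$
where $k=O(t\log n)$. Add links from $v_i$ to $u_{i+1}$ for $1\le i\le2k-2$.

The links and the arcs $u_i\to v_i$ form a spanning pair of paths, from $u_1$ to $v_{2k-1}$ and from $u_{2k}$ to $v_{2k}$. The links and the arcs $u_i\to v_{i+1}$ form a spanning pair with the last vertices exchanged. (This is a directed version of the comparators in [9, 16].) We obtain a sorter of gain $1$ with
$$Z=\{u_1,u_{2k}\},\quad E=\varnothing,\quad T_1=\{v_{2k-1}\},\quad T_2=\{v_{2k}\}.$$
It costs $O(\log n)$ in $\Gamma_3$ and $O(t\log^2n)$ in $\Gamma_4$.

*Large sorters.* Let $1\le g\le m_*$. Take disjoint sets of sources $Z^*,E_1^*,E_2^*$, each of size $22g$, and disjoint sets of sinks $T_1^*,T_2^*$, each of size $44g$. For $i=1$ and then $i=2$, do the following.

Grow trees at $Z^*\cup E_i^*$ and $T_i^*$, so that $r=44g$. Any $g$ of the trees have more than $s_3/8800$ leaves in total. By property 4, a maximal matching between the leaves of $g$ sources and those of $g$ sinks has $\Omega(s_3)$ arcs. This is a fixed positive proportion of all arcs of $\Gamma_3$.

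There are at most $2^{88g}$ pairs of such $g$-sets. So a random sample of $O(g)$ arcs contains, with positive probability, a suitable arc for every pair. We thus get $O(g)$ routes such that any $g$ sources and any $g$ sinks are joined by one of them. Keep these routes and release the other new vertices.

The two route systems meet only in $Z^*$, whose vertices use one out-slot for each system. Apply Lemma 3 to both source–sink graphs, with cores in $E_i^*$ and $T_i^*$. From the vertices surviving both applications, choose $Z\subseteq Z^*$, $E_i\subseteq E_i^*$ and $T_i^\circ\subseteq T_i^*$, containing all surviving core vertices, with
$$|Z|=17g+3,\quad |E_1|=|E_2|=5g,\quad |T_1^\circ|=11g+1,\quad |T_2^\circ|=16g+2.$$
Discard all other sources and sinks and their routes, and build a spine for each of the two systems. Let $E$ consist of $E_1\cup E_2$ and the first vertices of both spines. Let $T_i$ consist of $T_i^\circ$ and the last vertex of the $i$th spine. Then
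$$|E|=10g+2,\qquad |T_1|=11g+2,\qquad |T_2|=16g+3.$$

Given $Z'\subseteq Z$ with $|Z'|\le|T_1|$, extend it to a set $Z_2\subseteq Z$ of size $11g+2$, and put $Z_1=Z\setminus Z_2$. Then $|Z_i\cup E_i|=|T_i^\circ|$ for $i=1,2$. By Lemma 3, routes of the $i$th system match these two sets. Applying Lemma 2 to each system gives a spanning path system in which all paths from $Z_2$ end in $T_2$.

We have built a sorter of gain $g$ with $|E|,|T_2|\le19g$. It costs $O(g\log(n/g))$ in $\Gamma_3$ and $O(tg\log^2(n/g))$ in $\Gamma_4$.

**Step 5: the router.** A link from a fresh source to a fresh sink is a router of order $1$. Apply Lemma 1 repeatedly, using links as the added paths. Use small sorters until the order is $19$. After that, at order $m<m_*$, use a large sorter of gain $\min(\lfloor m/19\rfloor,\,m_*-m)$. This produces a router of order $m_*$.

For $i=1,2$, the representing paths of $\Gamma_i$ form a route system with $O(m_*)$ routes. Give it a spine $\Lambda_i$ from $a_i$ to $b_i$. Link the outputs of the router to $A_1\cup A_2\cup\{a_1,a_2\}$, and link $B_1\cup B_2\cup\{b_1,b_2\}$ to its inputs. Let $R$ be the set of vertices of the router, these links and the spines $\Lambda_1,\Lambda_2$.

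The orders of the routers grow geometrically, except perhaps at the last step. Hence we use $O(m_*)$ sources and sinks, far fewer than $|A_3'|=|B_3'|$. The total costs in $\Gamma_3$ and $\Gamma_4$ are, respectively,
$$O\big(\log n+m_*\log(n/m_*)\big)=o(x^{-35}n)$$
and
$$O\big(t\log^2n+tm_*\log^2(n/m_*)\big)=o(x^{-22}n).$$
These are $o(s_3)$ and $o(s_4)$, as promised.

**Step 6: absorption.** Lemma 2 and the definition of a router give the following.

> $(*)$ Let $\mathcal P$ be a family of disjoint directed paths from $A_1\cup A_2$ to $B_1\cup B_2$, with interiors outside $R$. Suppose that, for $i=1,2$, the vertices of $A_i\cup B_i$ not used by $\mathcal P$ have a perfect matching in $\Gamma_i$. Then $G$ has a directed cycle with vertex set $R\cup V(\mathcal P)$, whose arcs outside $\mathcal P$ lie in the support of $P$.

We also need a fact about $\Gamma_1$ and $\Gamma_2$.

> $(**)$ Let $i\in\{1,2\}$, and let $\rho:A_i\cup B_i\to[1/2,1]$ satisfy $\rho(A_i)=\rho(B_i)$. Then $\Gamma_i$ has a non-negative arc weighting with total $\rho(v)$ at each vertex $v$.

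By max-flow min-cut, it suffices to consider $S\subseteq A_i$ and $T\subseteq B_i$ with no arc between them, and to show $\rho(S)+\rho(T)\le\rho(B_i)$. By property 4, one of the sets, say $S$, has size less than $s_i$. Property 3 then gives $\rho(B_i\setminus T)\ge4|S|\ge\rho(S)$. This proves $(**)$.

Taking $\rho=1$ shows that $\Gamma_1$ and $\Gamma_2$ have perfect matchings. Then $(*)$ with $\mathcal P=\varnothing$ gives a cycle on $R$ in the support of $P$. Hence $|R\cap X|=|R\cap Y|$.

Now let $w$ be as in the statement. For $v\in X\setminus R$, distribute weight $f^+(v)$ over the arcs from $v$ to $B_1$, proportionally to $P$. For $v\in Y\setminus R$, distribute $f^-(v)$ in the same way over the arcs from $A_1$ to $v$. For kind (II), also send $f^+(v)$ to $B_2$ for $v\in Y\setminus R$, and take $f^-(v)$ from $A_2$ for $v\in X\setminus R$.

The load on any vertex of $A_i\cup B_i$ is at most
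$$x^{-38}d\cdot\frac{2x}{d}\cdot4x^{36}=\frac8x<\frac12.$$
By (4) and the identity $f^+(V)=f^-(V)$, the sets $A_i$ and $B_i$ have equal total loads. So $(**)$ lets us raise every load to $1$ using arcs of $\Gamma_i$.

Together with $w$, this is a fractional perfect matching between a copy of $(V\setminus R)\cup A_1\cup A_2$ and a copy of $(V\setminus R)\cup B_1\cup B_2$. Its support contains a perfect matching. The support of $w$ is acyclic, so this perfect matching consists of matchings in $\Gamma_1,\Gamma_2$ and a family $\mathcal P$ as in $(*)$ that covers $V\setminus R$. Now $(*)$ gives a Hamilton cycle. ∎

## 5. Proofs of the theorems

Call a digraph on $n$ vertices with in- and out-degrees at most $d$ *$\gamma$-robust* if $e(S,T)\ge\gamma d\min(|S|,|T|)$ whenever $|S|+|T|\ge n$.

Condition (1) implies $(1/x)$-robustness. To see this, assume by symmetry that $|S|\le|T|$. If $T\ne V$, average (1) over the subsets of $S$ of size $n-|T|$. If $T=V$, apply (1) to single vertices.

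**Lemma 8.** Let $0<\gamma\le1$. A $\gamma$-robust digraph has a doubly stochastic arc weighting with all arc weights in $[\gamma/(2d),\,2/(\gamma d)]$.

*Proof.* First give each arc weight $\gamma/(2d)$. The remaining out-demands $a(v)$ and in-demands $b(v)$ lie in $[1-\gamma/2,1]$ and have equal totals. By max-flow min-cut, they can be met with additional weights at most $1/(\gamma d)$, provided that for all $S,T$
$$a(S)+b(T)-b(V)\le \frac{e(S,T)}{\gamma d}.$$
By symmetry assume $|S|\le|T|$. If $|S|+|T|\ge n$, the right side is at least $|S|$, which suffices.

Otherwise put $k=n-|S|-|T|$. Adding $k$ vertices to $T$ shows that $e(S,T)\ge(\gamma|S|-k)d$. The left side is at most
$$|S|-(1-\gamma/2)(|S|+k)\le(\gamma|S|-k)/2.$$
Since also $e(S,T)\ge0$, the inequality holds whatever the sign of $\gamma|S|-k$. ∎

Both proofs finish with a standard partition into random layers. Put $L=\lceil x^{40}\rceil$. Given a labelling of the vertices by $\mathbb Z_L$, a *layer* is a label class. An arc is *rising* if the label of its head is the label of its tail plus one.

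**Lemma 9.** Let $Q_1,Q_2$ be non-negative weightings of the arcs of $G$, with entries at most $4x/d$ and row and column sums at most $1$. There is a labelling such that:

1. every layer is $(3/L)$-sparse;
2. for each $v$ and $i$, the $Q_i$-weights of the rising arcs leaving and entering $v$ are within $L^{-2}$ of $Q_i(v,V)/L$ and $Q_i(V,v)/L$, respectively.

Suppose also that $G$ is a graph, and that we are given two disjoint edge sets, each either empty or of size at least $x^{400}$. Then we can also ensure that:

3. in each non-empty set, the proportion of edges having a rising orientation is $(1\pm1/L)\,2/L$.

*Proof.* Choose the labels independently and uniformly. By Hoeffding's inequality, each individual requirement in 1 and 2 fails with probability at most $2e^{-x}$. For 2, first condition on the label of $v$.

For 3, split each set into groups of between $x^{400}$ and $3x^{400}$ edges. The vertices of a group of $b$ edges can be ordered so that each has at most $\sqrt{2b}$ earlier neighbours in the group. Expose the labels in this order. When the second end of an edge is exposed, the edge gets a rising orientation with conditional probability $2/L$. The squares of the numbers of earlier neighbours sum to at most $b\sqrt{2b}$. By Azuma's inequality, the count differs from $2b/L$ by more than $2b/L^2$ with probability at most $2\exp(-\sqrt{2b}/L^4)\le2e^{-x}$.

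The dependency degree of all these events is polynomial in $d$, so the local lemma applies. ∎

**Proof of Theorem A.** Apply Lemma 8 with $\gamma=1/x$ to get a matrix $P$. Let $|S|+|T|\le n$, and say $|S|\ge|T|$. Robustness gives
$$P(S,V\setminus T)\ge \tfrac12x^{-2}|S|\ge \tfrac14x^{-2}(|S|+|T|).$$
The case $|T|\ge|S|$ is symmetric. So $P$ is a mixing weighting of kind (I). Let $R$ be given by Proposition 7 with $F=\varnothing$.

The digraph $G-R$ is $1/(2x)$-robust. Indeed, let $S,T\subseteq V\setminus R$ with $|S|+|T|\ge n-|R|$ and, say, $|S|\le|T|$. Then
$$e(S,T)= e(S,T\cup R)-e(S,R)\ge(x^{-1}-x^{-10})d|S|.$$
Lemma 8 therefore gives a doubly stochastic weighting $Q$ of $G-R$ with entries at most $4x/d$.

Apply Lemma 9 with $Q_1=Q$ and $Q_2=0$. Put $w=LQ/(1+1/L)$ on all rising arcs of $G-R$ except those from layer $L-1$ to layer $0$, and put $w=0$ elsewhere. The support of $w$ is acyclic. The deficits are non-negative, and are at most $2/L$ outside layers $0$ and $L-1$. So they are $O(1/L)$-sparse, and Proposition 7 gives a Hamilton cycle. ∎

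**Proof of Theorem B.** Let $(X,Y)$ be a maximum cut with $|X|\ge|Y|$. Call its edges *crossing* and the other edges *inner*. For every set $S$, at least half of the edges leaving $S$ are crossing, since otherwise switching the sides of the vertices in $S$ would enlarge the cut.

So the crossing graph has minimum degree at least $d/2$ and edge expansion at least $d/(2x)$. Weight $1/d$ on crossing arcs is therefore a mixing weighting of kind (II). The extra work in this proof is to achieve (4) exactly.

*Choosing the absorber.* Let $E_X,E_Y$ be the sets of inner edges in $X$ and $Y$. By regularity,
$$|X|-|Y|=2(|E_X|-|E_Y|)/d. \tag{5}$$
If $|E_Y|<x^{450}$, discard all of $E_Y$ and equally many edges of $E_X$. This preserves (5). In either case each of the two sets is now empty or has at least $x^{450}$ edges, because $|E_X|-|E_Y|$ is a non-negative multiple of $d/2$.

Apply Proposition 7 repeatedly to get $\lfloor x^2\rfloor$ disjoint sets $R$, taking $F$ to be the union of the earlier ones. Every edge meets at most two of them. So one of them meets only an $O(x^{-2})$ proportion of each of $E_X$ and $E_Y$. Fix this $R$, and put $X'=X\setminus R$ and $Y'=Y\setminus R$.

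*Reweighting.* Give every crossing edge of $G-R$ weight $1/d$. Give the edges of $E_X$ that avoid $R$ equal weights with total $|E_X|/d$, and do the same for $E_Y$. These inner weights are $(1+O(x^{-2}))/d$. The total weight at a vertex $v\notin R$ is then $1-b(v)$, where $|b(v)|=O(x^{-2})$. By (5) and $|R\cap X|=|R\cap Y|$, we have $b(X')=b(Y')$.

We seek a flow on the crossing edges of $G-R$, of size at most $1/(2d)$ on each edge, with net outflow $b(v)$ at $v\in X'$ and $-b(v)$ at $v\in Y'$. A set $S$ of at most half the remaining vertices has net supply $O(x^{-2}|S|)$ in absolute value. The capacity of its boundary is at least
$$\Big(\frac d{2x}-\frac d{x^{10}}\Big)\frac{|S|}{2d}\ge\frac{|S|}{8x}.$$
So the flow exists by max-flow min-cut. Add to the weight of each crossing edge its signed flow from $X'$ to $Y'$. This gives a symmetric doubly stochastic weighting $Q$ of $G-R$ with entries at most $2/d$. Inner degrees are at most $d/2$, so the crossing weight at each vertex is at least $1/3$.

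*Layering.* Apply Lemma 9 to the crossing and inner parts of $Q$, and to the edges of $E_X$ and $E_Y$ that avoid $R$. By averaging, one of the $L$ transitions between consecutive layers contains at most a $2/L$ proportion of the rising arcs from each of these two edge sets. Remove the arcs of that transition. The remaining rising arcs form an acyclic digraph. Give them weight $LQ$.

The total weight inside $X'$ is now $(1+O(1/L))\,Q(X',X')$, and similarly for $Y'$. Rescale the inner weights on each side by a factor $1+O(1/L)$ to make these totals exactly $Q(X',X')$ and $Q(Y',Y')$. Then multiply the crossing weights by $1-C/L$, for a large absolute constant $C$. Call the result $w$.

Since each vertex has crossing $Q$-weight at least $1/3$, all row and column sums of $w$ are at most $1$. Outside the two layers of the removed transition they are $1-O(1/L)$. So the deficits are non-negative and $O(1/L)$-sparse. Finally,
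$$f^+(X)-f^-(Y)=|X'|-|Y'|-Q(X',X')+Q(Y',Y')=0,$$
because $Q$ is doubly stochastic. Proposition 7 gives a Hamilton cycle.

The last sentence of the theorem follows from the standard bound $e(S,V\setminus S)\ge(d-\lambda_2)|S|(n-|S|)/n$. ∎

## 6. Proofs of the corollaries

We use the mixing inequality for an $(n,d,\lambda)$-digraph:
$$\Big|e(S,U)-\frac dn|S||U|\Big|\le\lambda\sqrt{|S|(1-|S|/n)\,|U|(1-|U|/n)}.$$

**Proof of Corollary C.** Let $|S|+|T|=n$. By symmetry assume $|S|=\sigma n$ with $\sigma\le1/2$. The set $V\setminus T$ also has size $\sigma n$, so the number of arcs of the host from $S$ to $V\setminus T$ is at most
$$(d\sigma+\lambda(1-\sigma))|S|\le\tfrac12(d+\lambda)|S|.$$
Hence the subdigraph has at least $d^{1-c}|S|$ arcs from $S$ to $T$, and Theorem A applies. ∎

For sharpness, let $\lambda<d$ be an integer with $d-\lambda$ even and $\lambda/\sqrt d$ large. Join two disjoint $(d+\lambda)/2$-regular graphs of equal order by a $(d-\lambda)/2$-regular bipartite graph. Choose all three with non-trivial singular values $O(\sqrt d)$, for instance at random. The result is an $(n,d,\lambda)$-graph with a disconnected spanning subgraph of degree $(d+\lambda)/2$. A related example appears in [3].

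**Proof of Corollary D.** Put $\delta=3/8+\varepsilon$. Suppose there is a sequence of counterexamples with $d/\lambda\to\infty$, and hence $d\to\infty$. By Theorem A, after reversing all arcs if necessary, each has sets $S,U$ with $0<|S|=|U|\le n/2$ such that $o(d|S|)$ arcs go from $S$ to $V\setminus U$.

Pass to a subsequence on which $|S\cap U|/n\to a$ and $|S\setminus U|/n=|U\setminus S|/n\to b$. Counting the arcs with tail in $S$, and using mixing in the host, gives
$$\delta\le a+b\le1/2.$$

Only $o(dn)$ arcs lie inside $S\setminus U$, and each host edge carries at most one arc. Summing in- and out-degrees over $S\setminus U$ therefore gives $2\delta b\le b(1-b)$. Thus $b<1/4$, and so $a>0$.

All but $o(dn)$ arcs with tail in $S\cap U$ end in $U$. This gives $\delta a\le a^2/2+ab$. Hence
$$\delta\le\frac{a+b}2+\frac b2<\frac14+\frac18=\frac38,$$
a contradiction. ∎
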